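\documentclass[reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The energy identity for polarized K\"ahler-Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Along a non-collapsed sequence of Einstein manifolds, the $L^2$ norm of the curvature may concentrate on a set of codimension four. Naber conjectured that the density of the lost energy is a finite sum of energies of four-dimensional Ricci-flat bubbles. We prove this in every dimension for polarized K\"ahler-Einstein manifolds, in particular for all compact K\"ahler manifolds with $\Ric=\pm g$. The density equals $32\pi^2(\chi-1/|\Gamma|)$, where $\chi$ is the Euler characteristic of a transversal slice and $1/|\Gamma|$ is the transgression of the Pfaffian on the link $S^3/\Gamma$. We deduce a formula for the second Chern number with a contribution from the singular set, and an explicit bound for the volume of that set.
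\end{abstract}
\maketitle

\section{Introduction}

When Einstein metrics degenerate without collapsing, part of the energy $\int|\Rm|^2$ disappears into the singular set of the limit. In dimension four the loss is completely understood: it is carried by finitely many Ricci-flat ALE spaces which bubble off at isolated points \cite{An,BKN,Ti,Ba,AC}. In dimension $n>4$ the energy concentrates along an edge of dimension $n-4$. The bubbles may change size and shape along the edge at a rate which is not controlled a priori, and energy could be stored in this variation. In this article we show that this does not happen for polarized K\"ahler-Einstein metrics.

\subsection*{The defect measure and its bubbles}
Throughout, $m\geq3$, $n=2m$ and $\ell=m-2$. The norm of the curvature is $|\Rm|^2=\sum R_{abcd}^2$.

\begin{definition}
For $\kappa>0$, let $\cK=\cK(m,\kappa)$ be the class of compact connected K\"ahler manifolds $(M,g,\omega)$ of complex dimension $m$ such that
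\begin{itemize}
\item[(i)] $\Ric=\lambda g$ with $|\lambda|\leq1$;
\item[(ii)] $\vol\,B_r(x)\geq\kappa r^n$ for all $x\in M$ and $r\leq1$;
\item[(iii)] the class of $\omega/2\pi$ is integral.
\end{itemize}
\end{definition}

Condition (iii) is the polarization. It is automatic for $\lambda=\pm1$, since then $[\omega/2\pi]=\pm c_1(M)$.

Let $M_i\in\cK$ converge in the pointed Gromov-Hausdorff sense to a space $X$, with regular part $X_\reg$ and singular set $S$. By the work of Jiang and Naber \cite{JN}, after passing to a subsequence the energy measures $\mu_i:=|\Rm|^2dv_{g_i}$ converge to
\begin{equation}\label{defect}
\mu=|\Rm|^2dv\bigr|_{X_\reg}+e\,\cH^{n-4}\bigr|_S
\end{equation}
for a bounded function $e\geq 0$ on $S$, the \emph{defect density}.

\begin{definition}
A \emph{bubble} at $x\in S$ is a non-flat Ricci-flat ALE orbifold $B$ of dimension four, together with centers $y_i\to x$ and scales $r_i\to0$, such that along a subsequence
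\[(M_i,r_i^{-2}g_i,y_i)\longrightarrow\bR^{n-4}\times B.\]
Its energy is $E(B):=\int_{B_\reg}|\Rm|^2dv$. Two bubbles along the same subsequence are \emph{distinct} if
\[\frac{r_i}{r_i'}+\frac{r_i'}{r_i}+\frac{d(y_i,y_i')}{r_i+r_i'}\longrightarrow\infty.\]
\end{definition}

\subsection*{The energy identity}
Naber \cite{Na} conjectured that, for non-collapsed limits with bounded Ricci curvature, $e(x)$ is for almost every $x$ the sum of the energies of finitely many bubbles at $x$. Our main result is that the conjecture holds in the class $\cK$.

\begin{theorem}\label{T1}
Let $M_i\in\cK$ converge to $X$, with defect density $e$. For $\cH^{n-4}$-almost every $x\in S$ there exist a subsequence, smooth complex surfaces $F_i\subset M_i$ shrinking to $x$, and pairwise distinct bubbles $B_1,\ldots,B_N$ at $x$ with centers on $F_i$, such that
\[e(x)=\sum_{a=1}^NE(B_a)=\lim_{i\to\infty}\int_{F_i}|\Rm_{g_i}|^2dA.\]
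\end{theorem}

The second equality says that the listed bubbles carry all the energy of the slice $F_i$, so that none is left in the necks between them.

We do not prove the conjecture for general Riemannian metrics, nor for Ricci-flat K\"ahler metrics without a polarization. Condition (iii) enters through Lemma \ref{potential}, which provides a K\"ahler potential near the edge. No such potential exists when, for instance, the exceptional curves of a crepant resolution shrink.

\subsection*{Edge singularities and the odd Pfaffian}
Cibotaru and Moroianu \cite{CM} proved Gauss-Bonnet formulas for metrics with conical and edge singularities. The singular locus contributes through a transgression of the Pfaffian on the link, which they call the odd Pfaffian. For the link $S^3/\Gamma$ its normalized integral is $1/|\Gamma|$. The same term governs the defect density.

\begin{theorem}\label{T2}
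For $\cH^{n-4}$-almost every $x\in S$, the space $X$ has a tangent cone $\bC^{\ell}\times\bC^2/\Gamma_x$ at $x$, the surfaces $F_i$ of Theorem \ref{T1} can be chosen with Euler characteristic $\chi_x$ independent of $i$, and
\[e(x)=32\pi^2\left(\chi_x-\frac1{|\Gamma_x|}\right)\geq16\pi^2.\]
\end{theorem}

Global consequences for Chern numbers are drawn in Section \ref{Sapp}.

\subsection*{Slices and transgressions}
The idea that we take from \cite{CM} is to conjugate a connection by a bundle map which degenerates at the edge, and then to compare characteristic forms by a transgression, which has to be evaluated only on the link. In \cite{CM} the bundle map is multiplication by the boundary-defining function on the vertical directions. Here it is the differential of a holomorphic map $u_i$ approximating the projection onto the edge, restricted to the normal bundle of a fiber. This computes the integral of the second Chern form on the fiber without any information about the metric near the edge.

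The K\"ahler potential then shows that the energy of $M_i$ per unit volume of the edge has the same limit as this integral. The two quantities are also related by a pointwise inequality. Asymptotic equality forces $du_i$ to be almost an orthogonal projection at most points, counted with respect to the energy. A covering argument produces an entire fiber with this property. Every blow-up along that fiber splits off $\bR^{n-4}$, and the energy identity reduces to the additivity of the Euler characteristic.

\subsection*{Historical notes}
The structure theory of non-collapsed limits is due to Cheeger and Colding \cite{CC1,CC2}. That $S$ has codimension four was shown in the K\"ahler case by Cheeger, Colding and Tian \cite{CCT,CT}, and in general by Cheeger and Naber \cite{CN}. The papers \cite{CCT,CT} already use characteristic forms and their transgressions on slices to bound the energy from below. The closest result to ours is the $L^2$ bound of Jiang and Naber \cite{JN}, which gives \eqref{defect} but does not identify $e$. To our knowledge the energy identity was not known for $\cK(m,\kappa)$ with $m\geq3$.

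For gauge fields and harmonic maps, where the background metric is fixed, energy identities above the critical dimension go back to Tian \cite{Ti2} and Lin-Rivi\`ere \cite{LR}. The case of stationary Yang-Mills fields was settled by Naber and Valtorta \cite{NV}. Choosing a generic slice by a covering argument is a standard step in this literature. For Hermitian Yang-Mills connections, Sibley and Wentworth \cite{SW} computed the multiplicities by transgression on transversal slices. Our K\"ahler potentials come from the peak section construction of Donaldson and Sun \cite{DS}, and the integration by parts in Proposition \ref{density} is the one of Chern-Levine-Nirenberg and Bedford-Taylor \cite{BT}.

\section{Limits of K\"ahler-Einstein metrics. General facts}

We collect here the known results that will be used. The letter $C$ denotes constants independent of $i$.

The class $\cK$ is stable under multiplication of the metric by a positive integer. If $r_i\to0$, we may change $r_i$ by a factor tending to $1$ so that $r_i^{-2}$ is an integer. This does not affect pointed limits, and we do it without further comment. Limits of $(M_i,r_i^{-2}g_i,y_i)$ with $r_i\to0$ are called \emph{blow-up limits}.

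\begin{itemize}
\item[(L1)] \cite{An2,CC1,CC2} Every pointed sequence in $\cK$ subconverges to a space $X$, and volumes of balls converge. The set $X_\reg$ of points of volume density $1$ is an open, dense, connected K\"ahler-Einstein manifold, on which the metrics and complex structures converge smoothly. Tangent cones are metric cones. Outside a set of Hausdorff dimension at most $n-5$, every point has a tangent cone which splits off $\bR^{n-4}$. A blow-up limit in which $r^{-n}\vol\,B_r(y)$ is constant is a metric cone with vertex $y$.

\item[(L2)] \cite{JN} The set $S$ is $(n-4)$-rectifiable, and for $r\leq1$
\[\mu_i(B_r(x))\leq C(m,\kappa)\,r^{n-4},\qquad\cH^{n-4}(S\cap B_r(x))\leq C(m,\kappa)\,r^{n-4}.\]

\item[(L3)] \cite{CC1,CN} Let $\lambda_i\to0$, and let $v_i$ be uniformly Lipschitz harmonic maps to $\bR^k$, defined on balls of radii tending to infinity about the base points and vanishing at those points. Suppose that the Gram matrices $\langle\nabla v_i^a,\nabla v_i^b\rangle$ tend to the identity in $L^1$ on every fixed ball. Then $X$ splits isometrically as $\bR^k\times B$, and $v_i$ subconverges to the projection.

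\item[(L4)] \cite{CY,SC} On balls of bounded radius in manifolds of $\cK$, the gradient estimate for harmonic functions and Moser's mean value inequality hold with uniform constants. So does the weak Harnack inequality: if $r\leq 1$ and $f>0$ satisfies $\Delta f\leq C_0f$ on $B_{4r}(x)$, then the mean of $f$ on $B_r(x)$ is at most $C\inf_{B_r(x)}f$.
\end{itemize}

By (L1) and (L2), a weak limit $\mu$ of the $\mu_i$ has the form \eqref{defect}. Let $v_{k}$ be the volume of the unit ball of $\bR^k$.

\begin{lem}\label{lebesgue}
For $\cH^{n-4}$-almost every $x\in S$ we have $\mu(B_s(x))/(v_{n-4}s^{n-4})\to e(x)$ as $s\to0$.
\end{lem}
\begin{proof}
A rectifiable metric space of finite Hausdorff measure has density $1$ almost everywhere \cite{Ki}. In particular $\cH^{n-4}|_S$ is asymptotically doubling almost everywhere, so the Lebesgue differentiation theorem applies to $e$. The restriction of $\mu$ to $X\setminus S$ has $(n-4)$-density zero at almost every point of $S$ \cite[2.10.19]{Fe}.
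\end{proof}

\begin{lem}\label{factor}
If a blow-up limit splits as $\bR^{n-4}\times B$, then $B$ is a Ricci-flat ALE orbifold with one end and finitely many singular points. If moreover $B$ is a singular metric cone, then the limit is $\bC^\ell\times\bC^2/\Gamma$, where $\Gamma\subset U(2)$ is nontrivial and acts freely on $S^3$.
\end{lem}
\begin{proof}
In a blow-up limit the volume bound (ii) and the bounds of (L2) hold for all $r$. Hence $B$ has Euclidean volume growth, finitely many singular points and finite energy. The same applies to its tangent cones, at points or at infinity. Their links are therefore smooth, and they are connected by (L1). Being three-dimensional and Einstein, the links are spherical space forms. The removable singularity theorem and the construction of coordinates at infinity in \cite{An,BKN,Ti} give the first claim.

If $B=\bR^4/\Gamma$, the parallel complex structure of the limit lifts to a constant one on $\bR^{n-4}\times(\bR^4\setminus0)$. It commutes with $\Gamma$, so it preserves the fixed space $\bR^{n-4}$ and its orthogonal complement.
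\end{proof}

\section{Gauss-Bonnet with conical boundary}

For a compact oriented Riemannian four-manifold $Y$ with boundary, the Gauss-Bonnet formula \cite{Ch} reads
\begin{equation}\label{GB}
\frac1{4\pi^2}\int_Y\Pf=\chi(Y)-\tau(\partial Y),
\end{equation}
where $\tau(\partial Y)$ is the integral of a universal polynomial in the curvature and the second fundamental form. A Euclidean ball shows that $\tau=1$ for a round sphere in $\bR^4$. Hence for a cross-section of the flat cone $\bR^4/\Gamma$,
\begin{equation}\label{link}
\tau=\pm\frac1{|\Gamma|},
\end{equation}
with the plus sign when the exterior normal points away from the vertex. This is the odd Pfaffian term of \cite{CM}.

\begin{lem}\label{ALE}
Let $B$ be a Ricci-flat ALE orbifold of dimension four, with local groups $\Gamma_1,\ldots,\Gamma_k$ and group $\Gamma_\infty$ at infinity. Then
\[\frac{E(B)}{32\pi^2}=\chi(B_\reg)+\sum_{j=1}^k\frac1{|\Gamma_j|}-\frac1{|\Gamma_\infty|}.\]
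\end{lem}
\begin{proof}
This is well known. For a Ricci-flat metric $\Pf=\frac18|\Rm|^2dv$. Apply \eqref{GB} to a large coordinate ball from which small balls about the singular points have been removed, and pass to the limit using \eqref{link} and scale invariance.
\end{proof}

\begin{example}
The Eguchi-Hanson space has $\chi=2$ and $|\Gamma_\infty|=2$, so its energy is $48\pi^2$.
\end{example}

In higher dimensions the role of the Pfaffian is played by the closed $(2,2)$-form
\begin{equation}\label{Theta}
\Theta:=-2\sum_{a,b=1}^nR_{ab}\wedge R_{ab}=16\pi^2(2c_2-c_1^2),
\end{equation}
where $R_{ab}$ are the curvature $2$-forms in an orthonormal frame and $c_1,c_2$ are the Chern forms.

\begin{lem}\label{pointwise}
On $M\in\cK$ we have
\[\Theta\wedge\frac{\omega^\ell}{\ell!}=(|\Rm|^2-2n\lambda^2)\,dv,\]
and $\Theta|_P\leq|\Rm|^2\vol_P$ for every oriented $4$-plane $P$.
\end{lem}
\begin{proof}
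Diagonalizing a real $(1,1)$-form $\alpha$ gives
\[-\alpha\wedge\alpha\wedge\omega^\ell/\ell!=(|\alpha|^2-\langle\alpha,\omega\rangle^2)\,dv.\]
The forms $R_{ab}$ have type $(1,1)$, and they satisfy $2\sum|R_{ab}|^2=|\Rm|^2$ and $\sum\langle R_{ab},\omega\rangle^2=|\Ric|^2$. This proves the identity. The inequality holds because $|\alpha\wedge\alpha|\leq|\alpha|^2$ for $2$-forms on $\bR^4$.
\end{proof}

\section{Edge degenerations: the energy density}

\begin{definition}
An \emph{edge sequence} with group $\Gamma$ is a pointed sequence $(M_i,p_i)$ in $\cK$, with $\lambda_i\to0$, which converges to $(\bC^\ell\times\bC^2/\Gamma,0)$. Here $\Gamma\subset U(2)$ is nontrivial and acts freely on $S^3$. We write points of the limit as $(z,w)$ and call $\{w=0\}$ the \emph{edge}. A \emph{slicing} is a sequence of holomorphic maps $u_i:B_{16}(p_i)\to\bC^\ell$ converging uniformly to $z$.
\end{definition}

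Statements about such sequences are meant for large $i$. We abbreviate $B_R(p_i)$ to $B_R$ and put $dd^c=\frac{\sqrt{-1}}2\partial\bar\partial$, so that $dd^c|z|^2$ is the Euclidean K\"ahler form. The next lemma is the construction of \cite{DS} in the case of a flat cone.

\begin{lem}\label{potential}
Every edge sequence admits a slicing. Moreover, there are uniformly Lipschitz smooth functions $\rho_i$ on $B_{16}$ with $dd^c\rho_i=\omega_i$ and $\rho_i\to|z|^2+|w|^2$ uniformly.
\end{lem}
\begin{proof}
By (iii) there is a Hermitian holomorphic line bundle $L_i\to M_i$ with curvature $-\sqrt{-1}\,\omega_i$. On the regular part $U$ of the cone, let $L$ be the trivial bundle with a holomorphic frame $\sigma$ of norm $|\sigma|^2=e^{-(|z|^2+|w|^2)/2}$. Its curvature is $-\sqrt{-1}\,\omega$.

Exhaust $U$ by compact domains homotopy equivalent to $S^3/\Gamma$, and embed them in $M_i$ using (L1). Their second real cohomology vanishes, so on each of them $\omega_i-\omega=d\alpha_i$ with $\alpha_i\to0$ smoothly. After correcting its connection by $\alpha_i$, the bundle $L_i\otimes L^{-1}$ is flat, and its holonomy is a character of $\Gamma$. Put $k=|\Gamma|$. We obtain unitary identifications of $L_i^k$ with $L^k$ under which the connections converge.

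The edge has codimension four, so there are cut-off functions $\eta\in C_c^\infty(U)$ for which
\[\int_U\left(|\nabla\eta|^2+(1-\eta)^2\right)(1+|z|^2)\,|\sigma^k|^2\]
is arbitrarily small. Transplant $\eta\sigma^k$ and $\eta z_a\sigma^k$ to $M_i$. Since $k+\lambda_i\geq1$, H\"ormander's estimate shows that every smooth section $s$ of $L_i^k$ lies within $L^2$ distance $C\|\bar\partial s\|$ of a holomorphic one. A diagonal argument gives holomorphic sections $s_i^0,\ldots,s_i^\ell$, bounded in $L^2$, which converge on compact subsets of $U$ to $\sigma^k,z_1\sigma^k,\ldots,z_\ell\sigma^k$.

Moser iteration bounds $|s_i^a|$ and $|\nabla s_i^a|$ uniformly \cite[Prop.~2.1]{DS}. Hence $|s_i^0|\to|\sigma|^k$ uniformly on $B_{16}$. Take $\rho_i=-\frac2k\log|s_i^0|^2$ and $u_i=(s_i^1/s_i^0,\ldots,s_i^\ell/s_i^0)$.
\end{proof}

Fix such potentials, and let $u_i$ be \emph{any} slicing. By (L4), $u_i$ is uniformly Lipschitz on $B_{12}$. By elliptic regularity, $u_i$ and $\rho_i$ converge smoothly away from the edge. Set
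\[\psi_i:=\rho_i-|u_i|^2,\qquad Y_{i,t}:=\{u_i=t,\ \psi_i\leq1/4\}\quad\text{for }|t|<3.\]
Then $\psi_i\to|w|^2$ uniformly, and $Y_{i,t}$ is a compact subset of $B_4$. We call $t$ \emph{regular} if $u_i$ is a submersion along $Y_{i,t}$.

\begin{prop}\label{fiber}
The fibers $Y_{i,t}$ with $t$ regular have the same Euler characteristic $\chi_i$. Uniformly in regular $t$,
\[\int_{Y_{i,t}}\Theta=32\pi^2\left(\chi_i-\frac1{|\Gamma|}\right)+o(1).\]
\end{prop}
\begin{proof}
On $\{|u_i|<3,\ \psi_i\leq1/4\}$ the map $u_i$ is proper. By smooth convergence it is a submersion where $\psi_i\geq1/8$, and so is its restriction to $\{\psi_i=1/4\}$. By the theorems of Remmert and Sard, its critical values form a proper analytic subset of the ball $\{|t|<3\}$. The complement is connected, so the regular fibers are diffeomorphic by Ehresmann's theorem.

Let $Y$ be a regular fiber with its induced K\"ahler metric, and write $TM_i|_Y=TY\oplus N$ orthogonally. The map $\varphi:=du_i|_N$ is an isomorphism of $N$ with the trivial bundle $\bC^\ell$, although we have no bound on $\varphi^{-1}$ near the edge. Besides the Levi-Civita connection $\nabla$ of $M_i$, the complex vector bundle $TM_i|_Y$ carries the connection
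\[\nabla':=\nabla^Y\oplus(\varphi^{-1}\circ d\circ\varphi).\]
The second summand is flat, so $c_2(\nabla')=c_2(\nabla^Y)=\Pf(\nabla^Y)/4\pi^2$. On the other hand $c_2(\nabla)-c_2(\nabla')=dT$, where the transgression $T$ is a universal polynomial in $\nabla-\nabla'$ and the two curvatures, every term of which contains $\nabla-\nabla'$.

Near $\partial Y$ all the data converge smoothly to those of the flat product, for which $\nabla=\nabla'$. Therefore $\int_{\partial Y}T\to0$, and \eqref{GB} and \eqref{link} give
\[\int_Yc_2(\nabla)=\chi_i-\frac1{|\Gamma|}+o(1).\]
Finally $c_1(\nabla)=\lambda_i\omega_i/2\pi$, and $\int_Y\omega_i^2=\int_Ydd^c\rho_i\wedge\omega_i$ is bounded by Stokes' theorem. So the term $c_1^2$ in \eqref{Theta} contributes $o(1)$.
\end{proof}

Let $G_i$ be the Gram matrix of the gradients of the $2\ell$ real components of $u_i$, and let $J_i=\sqrt{\det G_i}$. Fix a smooth function $\zeta:\bR\to[0,1]$ equal to $1$ on $(-\infty,1/8]$ and supported in $(-\infty,1/4)$. For a smooth $\phi\geq0$ with compact support in $\{|t|<3\}$, put
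\[h_i:=\phi(u_i)\,\zeta(\psi_i)\in C_c^\infty(B_4).\]

\begin{prop}\label{density}
The integers $\chi_i$ are bounded. Along any subsequence on which $\chi_i=\chi$ is constant, $\mu_i$ converges on $B_3$ to $e\,\cH^{n-4}|_{\{w=0\}}$, where
\[e=32\pi^2\left(\chi-\frac1{|\Gamma|}\right)\geq16\pi^2.\]
Along such a subsequence, for every $\phi$ as above,
\begin{equation}\label{lower}
\liminf_{i\to\infty}\int h_iJ_i\,d\mu_i\geq\lim_{i\to\infty}\int h_i\,d\mu_i=e\int\phi\,dt.
\end{equation}
\end{prop}
\begin{proof}
Put $\beta_i=dd^c|u_i|^2$, so that $\omega_i-\beta_i=dd^c\psi_i$. The form
\[\Xi_i:=\Theta\wedge\sum_{j=0}^{\ell-1}\omega_i^j\wedge\beta_i^{\ell-1-j}\]
is closed, of type $(m-1,m-1)$, and $|\Xi_i|\leq C|\Rm|^2$ on $B_4$. The form $dd^ch_i$ is uniformly bounded, because $u_i$ is holomorphic and $du_i$, $d\psi_i$ and $dd^c\psi_i$ are bounded. Integrating by parts twice,
\[\left|\int h_i\,\Theta\wedge(\omega_i^\ell-\beta_i^\ell)\right|=\left|\int\psi_i\,dd^ch_i\wedge\Xi_i\right|\leq C\int_{B_4}|\psi_i|\,d\mu_i.\]
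The right-hand side tends to $0$. Indeed, $\mu_i(B_4)$ is bounded by (L2), $\mu_i\to0$ away from the edge, and $\psi_i\to|w|^2$ uniformly.

Now $\beta_i^\ell/\ell!$ is the pull-back of the volume form of $\bC^\ell$. Also $\Theta\to0$ uniformly where $\zeta(\psi_i)\neq1$ in $B_4$. By Lemma \ref{pointwise}, fiber integration and Proposition \ref{fiber},
\begin{equation}\label{chain}
\int h_i\,d\mu_i=\int h_i\,\Theta\wedge\frac{\beta_i^\ell}{\ell!}+o(1)=32\pi^2\left(\chi_i-\frac1{|\Gamma|}\right)\int\phi\,dt+o(1).
\end{equation}
So $\chi_i$ is bounded. Every limit of the $\mu_i$ is supported on the edge, and \eqref{chain} identifies it. Since $e\geq0$ and $0<1/|\Gamma|\leq1/2$, the integer $\chi$ is at least $1$, whence $e\geq16\pi^2$.

Finally, Lemma \ref{pointwise} applied to $P=\ker du_i$ gives $\Theta\wedge\beta_i^\ell/\ell!\leq J_i|\Rm|^2dv$, both sides being zero at critical points of $u_i$. Together with \eqref{chain} this proves \eqref{lower}.
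\end{proof}

\section{Edge degenerations: the choice of a slice}

\begin{definition}
A slicing is \emph{good} if $G_i\to I$ uniformly on $F_i:=u_i^{-1}(0)\cap B_1(p_i)$.
\end{definition}

For a good slicing $F_i$ is a smooth complex surface. The gradient flow of $\psi_i$ retracts it onto $Y_{i,0}$, so $\chi(F_i)=\chi_i$. The purpose of this section is to prove the following.

\begin{prop}\label{good}
After passing to a subsequence, every edge sequence admits a good slicing with $\int_{F_i}|\Rm|^2dA\to e$, where $e$ is the density of Proposition \ref{density}.
\end{prop}

We start with some observations valid for any slicing. For a unit vector $a\in\bR^{2\ell}$, the function $v=\langle a,u_i\rangle$ is harmonic. By Bochner's formula, $q=(|\nabla v|^2-1)_+$ satisfies $\Delta q\geq-C|\lambda_i|$ weakly on $B_{12}$. It is bounded and tends to $0$ away from the edge, so it tends to $0$ in $L^1$, uniformly in $a$. By the mean value inequality there are $\epsilon_i>|\lambda_i|$, $\epsilon_i\to0$, such that
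\begin{equation}\label{sharp}
G_i\leq(1+\epsilon_i)I\quad\text{on }B_8.
\end{equation}
This is the sharp gradient bound of \cite{CN}. Define
\[f_i:=2\ell(1+2\epsilon_i)-\tr G_i,\]
and let $A_i(x,r)$ be the mean of $f_i$ on $B_r(x)$. On $B_8$ we have
\[f_i\geq2\ell\epsilon_i,\qquad|G_i-I|\leq Cf_i,\qquad\Delta f_i\leq2|\lambda_i|\tr G_i\leq Cf_i,\]
and $f_i\to0$ in $L^1$. By (L4),
\begin{equation}\label{harnack}
A_i(x,r)\leq C\inf_{B_r(x)}f_i\qquad\text{for }x\in B_2,\ r\leq1.
\end{equation}

\begin{lem}\label{split}
Let $x_i\in B_2$ and $r_i\to0$. Suppose that $f_i(x_i)\to0$ or that $A_i(x_i,r_i)\to0$. Then a subsequence of $(M_i,r_i^{-2}g_i,x_i)$ converges to $\bC^\ell\times B$ with $B$ as in Lemma \ref{factor}, and $(u_i-u_i(x_i))/r_i$ converges to the projection.
\end{lem}
\begin{proof}
By \eqref{harnack}, $A_i(x_i,Rr_i)\to0$ for every $R\geq1$. Apply (L3).
\end{proof}

\begin{lem}\label{regularity}
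There exists $\delta_0\in(0,1/2)$ with the following property for all large $i$. If $x\in B_{3/2}$ and
\[r\leq\delta_0,\qquad A_i(x,r)\leq\delta_0,\qquad\mu_i(B_r(x))\leq\delta_0r^{n-4},\]
then $|\Rm|\leq r^{-2}$ on $B_{r/2}(x)$.
\end{lem}
\begin{proof}
Otherwise there are counterexamples $(x_i,r_i)$ along a subsequence, with $r_i$, $A_i(x_i,r_i)$ and $r_i^{4-n}\mu_i(B_{r_i}(x_i))$ all tending to $0$. By Lemma \ref{split}, the rescaled manifolds subconverge to some $\bC^\ell\times B$.

Suppose that the open unit ball of the limit contains a singular point. Rescaling further about that point, sufficiently slowly, we obtain an edge sequence whose energy on $B_3$ tends to $0$. This contradicts Lemma \ref{potential} and the bound $e\geq16\pi^2$ of Proposition \ref{density}. So the unit ball is regular, the convergence on it is smooth, and it is flat. Thus $r_i^2|\Rm|\to0$ uniformly on $B_{r_i/2}(x_i)$, a contradiction.
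\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
Take any slicing and a subsequence as in Proposition \ref{density}. Choose $\phi$ equal to $1$ on $\{|t|\leq5/2\}$.

\emph{Step 1: $f_i$ is small with respect to the energy.} By \eqref{sharp}, the eigenvalues of $G_i$ are $(1+\epsilon_i)\gamma_a$ with $\gamma_a\in[0,1]$. Put $\bar J_i=J_i/(1+\epsilon_i)^\ell\leq1$. Then $1-\gamma_a\leq1-\bar J_i^2$ for each $a$, so $f_i\leq C(\epsilon_i+1-\bar J_i)$. By \eqref{lower},
\begin{equation}\label{equality}
\int h_iJ_i\,d\mu_i\to e\int\phi\,dt,\qquad\int h_i(1-\bar J_i)\,d\mu_i\to0.
\end{equation}
Since $\mu_i\to0$ away from the edge, it follows that
\begin{equation}\label{small}
\int_{B_2}f_i\,d\mu_i\to0.
\end{equation}

\emph{Step 2: $f_i$ is small on most fibers.} Fix $\delta\in(0,1)$ and let $Z_i=\{x\in B_{3/2}\mid f_i(x)>\delta\}$. We claim that the Lebesgue measure of $u_i(Z_i)$ tends to $0$.

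Suppose that $x\in Z_i$, $r\leq\delta_0$ and $|\Rm|\leq r^{-2}$ on $B_{r/2}(x)$. Interior estimates for the harmonic map $u_i$ give $|\nabla f_i|\leq C/r$ on $B_{r/4}(x)$. Hence $f_i\geq\delta/2$ on a ball of radius comparable to $\delta r$, and $A_i(x,r)\geq c\,\delta^{n+1}$ with $c>0$ independent of $i$, $x$ and $r$.

Fix a positive $\delta'<\min(\delta,\delta_0,c\,\delta^{n+1})$. For $x\in Z_i$ the function $r\mapsto A_i(x,r)$ is continuous and tends to $f_i(x)>\delta'$ as $r\to0$. At $r=\delta_0$ it tends to $0$ as $i\to\infty$, uniformly in $x$. So there is $r_x<\delta_0$ with $A_i(x,r_x)=\delta'$. By the previous paragraph the conclusion of Lemma \ref{regularity} fails on this ball, and therefore $\mu_i(B_{r_x}(x))>\delta_0r_x^{n-4}$. By \eqref{harnack}, $f_i\geq\delta'/C$ on the ball. Thus
\[r_x^{n-4}\leq\frac C{\delta_0\delta'}\int_{B_{r_x}(x)}f_i\,d\mu_i.\]
Choose disjoint balls $B_{r_x}(x)$ whose fivefold enlargements cover $Z_i$. Since $u_i$ is uniformly Lipschitz and its target has real dimension $n-4$,
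\[|u_i(Z_i)|\leq C\sum r_x^{n-4}\leq\frac C{\delta_0\delta'}\int_{B_2}f_i\,d\mu_i.\]
The claim follows from \eqref{small}.

\emph{Step 3: most fibers have energy close to $e$.} For regular $t$ let
\[\mathcal E_i(t)=\int_{Y_{i,t}}\zeta(\psi_i)|\Rm|^2dA.\]
By Lemma \ref{pointwise} and Proposition \ref{fiber}, $\mathcal E_i(t)\geq e-o(1)$ uniformly in $t$. By the coarea formula and \eqref{equality}, $\int\phi\,\mathcal E_i\,dt\to e\int\phi\,dt$. Hence $\mathcal E_i\to e$ in measure on $\{|t|<1\}$.

By Steps 2 and 3 and a diagonal argument, there are $t_i\to0$ such that $\mathcal E_i(t_i)\to e$ and $f_i\to0$ uniformly on $u_i^{-1}(t_i)\cap B_{3/2}$. The slicing $u_i-t_i$ has the required properties, since the curvature tends to $0$ uniformly away from the edge.
\end{proof}

\section{Bubble trees}

\begin{prop}\label{tree}
Consider an edge sequence with group $\Gamma$ and a good slicing. After passing to a subsequence, there are pairwise distinct bubbles $B_1,\ldots,B_N$ at the vertex, with centers on $F_i$, such that
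\[\sum_{a=1}^NE(B_a)=32\pi^2\left(\chi(F_i)-\frac1{|\Gamma|}\right).\]
\end{prop}
\begin{proof}
We argue by induction on $|\Gamma|$. The proof of the inductive step also covers $|\Gamma|=2$, in which case no singular points occur in Step 1.

Suppose that $y_i\in F_i$ tends to the vertex and $s_i\to0$. Since the slicing is good, Lemma \ref{split} applies: the rescalings $(M_i,s_i^{-2}g_i,y_i)$ subconverge to some $\bC^\ell\times B$, and $u_i/s_i$ converges to the projection. By the implicit function theorem, $F_i$ converges smoothly to $\{0\}\times B$ away from the singular points. As $B_\reg$ is dense, every point of $\{0\}\times B$ is a limit of points of $F_i$. The same statements hold for the original sequence and its limit cone.

\emph{Step 1: the largest bubble.} Let $V_i(y,r)$ be the ratio of $\vol\,B_r(y)$ to the volume of an $r$-ball in the simply connected space form with Ricci curvature $-|\lambda_i|$. By Bishop-Gromov it is non-increasing in $r$, and it tends to $1$ as $r\to0$. Fix $\theta$ with
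\[\frac1{|\Gamma|}<\theta<\frac1{|\Gamma|-1}.\]
Let $r_i>0$ be the smallest radius for which there is a point $y_i\in Y_{i,0}$ with $V_i(y_i,r_i)\leq\theta$. There are points of $Y_{i,0}$ tending to the vertex, and at such points $V_i(\cdot,r)\to1/|\Gamma|$ for each fixed $r$. So $r_i$ exists and tends to $0$. Every limit point of $y_i$ has volume density at most $\theta<1$, so $y_i$ tends to the vertex.

Pass to a subsequence along which $(M_i,r_i^{-2}g_i,y_i)$ converges to $\bC^\ell\times B$. Let $q_1,\ldots,q_k$ be the singular points of $B$, with groups $\Gamma_j$, and choose $q_{ij}\in F_i$ converging to $(0,q_j)$. By minimality of $r_i$ we have $V_i(q_{ij},r)>\theta$ for $r<r_i$. Hence $1/|\Gamma_j|\geq\theta$, that is,
\begin{equation}\label{drop}
|\Gamma_j|<|\Gamma|.
\end{equation}
For $R\geq1$ we have $\theta\geq V_i(y_i,Rr_i)\geq V_i(y_i,1)\to1/|\Gamma|$. So the asymptotic volume ratio $1/|\Gamma_\infty|$ of the limit lies in $[1/|\Gamma|,\theta]$, which forces
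\begin{equation}\label{same}
|\Gamma_\infty|=|\Gamma|.
\end{equation}
If $B$ were flat it would be the cone $\bR^4/\Gamma_\infty$, against \eqref{drop} and \eqref{same}. Thus $B$ is a bubble.

\emph{Step 2: the neck.} Let $D_i(s)=F_i\cap B_s(y_i)$. Call a vector $\xi\in T_xF_i$ \emph{outward} if $\langle\xi,\dot\gamma\rangle>1/2$ at $x$ for every minimizing unit speed geodesic $\gamma$ of $M_i$ from $y_i$ to $x$. This condition is open and convex. We claim that, for $R$ and $i$ large, outward vectors exist at all $x\in F_i$ with $Rr_i/2\leq d(x,y_i)\leq7/8$.

Otherwise, along a subsequence, there are points $x_i$ without outward vectors whose distances $s_i=d(x_i,y_i)$ satisfy $s_i/r_i\to\infty$. Suppose that $s_i\to0$. By monotonicity and \eqref{same}, $V_i(y_i,as_i)\to1/|\Gamma|$ for every $a>0$. So any limit of $(M_i,s_i^{-2}g_i,y_i)$ is a metric cone with vertex at the base point, and by Lemma \ref{factor} it is of the form $\bC^\ell\times\bC^2/\Gamma'$. If $s_i$ stays bounded below, the same holds with the original cone. In both cases $x_i$ subconverges to a regular point $(0,w)$. The minimizing geodesics converge to the radial segment, which is tangent to the limit $\{0\}\times\bC^2/\Gamma'$ of $F_i$. This provides an outward vector at $x_i$, and the claim follows.

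A partition of unity now gives a smooth outward vector field on the neck. Along its flow, $d(\cdot,y_i)$ increases at rate at least $1/2$. As in the isotopy lemma of \cite{GS}, the sets $D_i(Rr_i)$ and $D_i(3/4)$ are therefore homeomorphic. The latter retracts onto $Y_{i,0}$, just as $F_i$ does. Hence
\begin{equation}\label{neck}
\chi(F_i)=\chi(D_i(Rr_i)).
\end{equation}

\emph{Step 3: additivity.} Take $R$ large and $\eta>0$ small, so that $B$ is almost conical outside the ball of radius $R/2$ about its base point, and also within distance $4\eta$ of each $q_j$. Cover $D_i(Rr_i)$ by the sets
\[D_{ij}:=F_i\cap B_{\eta r_i}(q_{ij})\]
and by the part $W_i$ of $D_i(Rr_i)$ at distance more than $\eta r_i/2$ from all the $q_{ij}$. By smooth convergence, and by radial vector fields as in Step 2, for large $i$ the set $W_i$ is homotopy equivalent to $B_\reg$ and $W_i\cap D_{ij}$ is homotopy equivalent to $S^3/\Gamma_j$. The latter has Euler characteristic zero. With \eqref{neck} we get
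\begin{equation}\label{add}
\chi(F_i)=\chi(B_\reg)+\sum_{j=1}^k\chi(D_{ij}).
\end{equation}

We may let $\eta=\eta_i$ tend to $0$ so slowly that \eqref{add} remains true, and that each $(M_i,(\eta_ir_i)^{-2}g_i,q_{ij})$ is an edge sequence with group $\Gamma_j$ and slicing $u_i/(\eta_ir_i)$. This slicing is good, because the Gram matrix is unchanged by rescaling, and its zero fiber in the unit ball is $D_{ij}$. By \eqref{same}, \eqref{add} and Lemma \ref{ALE},
\[\chi(F_i)-\frac1{|\Gamma|}=\frac{E(B)}{32\pi^2}+\sum_{j=1}^k\left(\chi(D_{ij})-\frac1{|\Gamma_j|}\right).\]
By \eqref{drop} the induction hypothesis applies to each term of the sum. The bubbles it provides have scales $o(r_i)$, so they are distinct from $B$. Those belonging to different $j$ have centers at distance comparable to $r_i$, so they are distinct from one another.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
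By (L1) and Lemmas \ref{lebesgue} and \ref{factor}, at almost every $x\in S$ the measure $\mu$ has density $e(x)$, and there are scales $s_j\to0$ along which $X$ converges to a cone $\bC^\ell\times\bC^2/\Gamma_x$. Let $p_i\in M_i$ converge to $x$. If $i(j)$ grows fast enough, then $(M_{i(j)},s_j^{-2}g_{i(j)},p_{i(j)})$ is an edge sequence, and in addition
\[s_j^{4-n}\left(\int\Bigl(1-\frac{d(\cdot,p_{i(j)})}{s_j}\Bigr)_+d\mu_{i(j)}-\int\Bigl(1-\frac{d(\cdot,x)}{s_j}\Bigr)_+d\mu\right)\to0.\]
Consequently the density $e$ given by Proposition \ref{density} for this edge sequence equals $e(x)$.

Choose a good slicing by Proposition \ref{good}, and a subsequence on which $\chi(F_i)=\chi_x$ is constant. Theorem \ref{T2} then follows from Proposition \ref{density}. By Proposition \ref{tree}, $e(x)=\sum E(B_a)$. The integral $\int_{F_i}|\Rm|^2dA$ is invariant under rescaling, and it tends to $e(x)$ by Proposition \ref{good}. In the original metrics the surfaces $F_i$ shrink to $x$, and the $B_a$ are bubbles at $x$. This proves Theorem \ref{T1}.
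\end{proof}

\section{Applications}\label{Sapp}

In this section $M_i\in\cK$ has bounded diameter and converges to $X$, along a subsequence for which \eqref{defect} holds. The first consequence is a formula of the type proved in \cite{CM} for edge metrics, now with no assumption on the form of the metric near $S$.

\begin{cor}\label{chern}
For all large $i$,
\[\int_{M_i}c_2\wedge\frac{\omega_i^\ell}{\ell!}=\int_{X_\reg}c_2\wedge\frac{\omega^\ell}{\ell!}+\int_S\left(\chi_x-\frac1{|\Gamma_x|}\right)d\cH^{n-4}(x).\]
\end{cor}
\begin{proof}
By \eqref{Theta} and Lemma \ref{pointwise}, $32\pi^2c_2\wedge\omega^\ell/\ell!=(|\Rm|^2+a_m\lambda^2)\,dv$ for a dimensional constant $a_m$. By volume convergence, \eqref{defect} and Theorem \ref{T2}, the left-hand side converges to the right-hand side. It belongs to the discrete set $(2\pi)^\ell\mathbb Z/\ell!$, so it is eventually constant.
\end{proof}

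The Miyaoka-Yau number of $M_i$ then bounds the size of the singular set, with a constant independent of $\kappa$.

\begin{cor}
For all large $i$,
\[\cH^{n-4}(S)\leq2\int_{M_i}\left(c_2-\frac m{2(m+1)}c_1^2\right)\wedge\frac{\omega_i^\ell}{\ell!}.\]
\end{cor}
\begin{proof}
The number $\int c_1^2\wedge\omega_i^\ell$ also lies in a discrete set. It converges to the corresponding integral over $X_\reg$, because $c_1=\lambda_i\omega_i/2\pi$. So Corollary \ref{chern} remains true with $c_2$ replaced by $c_2-\frac m{2(m+1)}c_1^2$. On a K\"ahler-Einstein manifold the resulting integrand is pointwise non-negative \cite{CO}, and $\chi_x-1/|\Gamma_x|\geq1/2$ by Theorem \ref{T2}.
\end{proof}

\end{document}
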